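# Attention and Exact Vector Search in Truly Sublinear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider softmax attention over $n$ keys in $\mathbb R^d$, where the product of a query norm and a key norm is at most $\rho$. We prove that if $d\log(2+\rho/\log n)=O(\log n)$, then attention can be evaluated to any inverse-polynomial accuracy in time $n^{1-\Omega(1)}$ per query, after near-linear preprocessing. The result holds for worst-case inputs and uses no search oracle.

It covers the whole critical regime $d,\rho=\Theta(\log n)$ of Alman and Song, and it gives truly subquadratic autoregressive decoding. Under the non-uniform Orthogonal Vectors conjecture, the condition is also necessary in every dimension $\omega(1)\le d\le O(\log n)$, even for constant error.

The same data structure solves exact nearest neighbor and maximum inner product search in truly sublinear time on every integer grid of polynomial size, whatever its dimension.

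## 1. Introduction

Let $k_1,\dots,k_n\in\mathbb R^d$ be keys with values $v_1,\dots,v_n$. For a query $q$, write

$$s_i=\langle q,k_i\rangle,\qquad M=\max_i s_i,\qquad \operatorname{Attn}(q)=\frac{\sum_i e^{s_i}v_i}{\sum_i e^{s_i}}.$$

We normalize so that $\|k_i\|\le1$, $\|v_i\|\le 1$ and $\|q\|\le\rho$.

Zharkov, Singal, Padaki and Andoni [ZSPA26] study attention given a perfect maximum inner product search oracle. They achieve error $\varepsilon$ with $O(1/\varepsilon^2)$ retrieved keys by lifting to dimension $d+1$. In their basic oracle model they prove that $\Omega(\min\{n,1/\varepsilon^2\})$ keys are needed. The model does not charge for the search itself. We address the underlying question: **when can attention be computed in sublinear time per token, with all costs counted and essentially no loss of accuracy?**

### Previous results

- **Small scores.** For $d=O(\log n)$ and $\rho=o(\log n)$, Alman and Song [AS23] answer $n$ queries with error $1/\mathrm{poly}(n)$ in time $n^{1+o(1)}$. Their entry bound $B$ corresponds to $\rho=B^2$. Their polynomial expansion gives no saving once it has $n$ monomials.
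- **Fixed dimension.** For constant $d$ and any temperature, Gupta et al. [GHSXY25] obtain time $\tilde O(n^{2-1/d})$. Huang and Chen [HC26] improve this to $\tilde O(n^{2-2/(\lfloor d/2\rfloor+1)})$.
- **Coarse accuracy.** Sampling, hashing and coreset methods [CKNS20, LAK26, ZSPA26] work in high dimension. Their query bounds are at least $1/\varepsilon$, so they give no saving at $\varepsilon=1/n$. The same gap appears for Gaussian kernel sums [AG24].
- **Hardness.** For each $\delta>0$, there are constants $c,c'$ for which time $n^{2-\delta}$ is conditionally impossible at $d=c\log n$, $\rho=c'\log n$ [AS23]. This holds even for constant error [HAPTP26]. With polynomially large entries, hardness holds in every superconstant dimension [SXY26, HC26].

These results are often summarized as saying that in logarithmic dimension, subquadratic attention is possible if and only if $\rho=o(\log n)$. The quantifiers do not imply this, since they leave each fixed pair $c,c'$ open. To my knowledge, no truly subquadratic algorithm was known for, say, $d=\rho=10\ln n$ and $\varepsilon=1/n$.

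### New results

Our condition is

$$d\,\log_2\!\Big(2+\frac{\rho}{\ln n}\Big)\le C\ln n, \tag{1}$$

where $C\ge1$ is an arbitrarily large constant.

**Theorem 1 (attention).** For all constants $C,a\ge1$ and $\eta\in(0,\frac12]$ there is $\delta>0$ such that the following holds under (1). The keys and values can be preprocessed in time $O(n^{1+\eta})$. Afterwards, for any fixed query, $\operatorname{Attn}(q)$ can be computed to error $n^{-a}$ in time $O(n^{1-\delta})$, with high probability. For fixed $a$ and $\eta$, one can take $\delta\ge1/\mathrm{poly}(C)$.

Condition (1) includes all of $d,\rho=O(\log n)$. It also includes, for example, $d=\sqrt{\log n}$ with $\rho=2^{O(\sqrt{\log n})}$.

**Corollary 2 (decoding).** Under (1), causal attention on a stream of $n$ tokens can be computed online to error $n^{-a}$ in total time $n^{2-\Omega(1)}$, with probability at least $1-n^{-a}$. Each token may depend on all earlier outputs.

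**Theorem 3 (exact search).** Let $U\ge1$ and $(2U+1)^d\le n^C$. Any $n$ points of $\{-U,\dots,U\}^d$ can be preprocessed in time $O(n^{1+\eta})$. Afterwards, for any fixed query in this grid, an exact Euclidean nearest neighbor, furthest neighbor or maximum inner product point can be found in time $O(n^{1-\delta})$, with high probability. Here $\delta\ge 1/\mathrm{poly}(C/\eta)$.

Polynomial savings for exact search were known in fixed dimension [Mat92]. They were also known for Boolean vectors of length $O(\log n)$; see [AW15, ACW16] for batches and [AJW25] for online partial match. I know of no earlier result covering the dimensions in between for every $C$.

The *non-uniform Orthogonal Vectors (OV) conjecture* says that for every $\delta>0$ there is $c$ with the following property. No randomized $O(n^{2-\delta})$-time algorithm, even with advice depending on $n$, decides whether two sets of $n$ vectors in $\{0,1\}^{\lfloor c\ln n\rfloor}$ contain an orthogonal pair. The OV conjecture remains open after the recently announced refutations of SETH; see [Chu26].

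**Theorem 4 (the condition is sharp).** Assume this conjecture. Suppose $\omega(1)\le d\le O(\log n)$ and $d\log(2+\rho/\ln n)=\omega(\log n)$. Then for no $\delta>0$ can attention for $n$ queries be computed in time $O(n^{2-\delta})$, even with values in $\{0,1\}$ and error $1/4$.

In particular, for $d=\Theta(\log n)$ the threshold for truly subquadratic attention lies between $\rho=O(\log n)$ and $\rho=\omega(\log n)$.

### Approach and credits

We split the relevant keys into a few precomputed sets, on each of which the scores lie in a short window, together with a sublinear list of exceptions. Each set is then summed using a low-degree polynomial. This step uses the coordinates of $q$, so the oracle lower bound of [ZSPA26] does not apply.

Local expansions go back to the fast Gauss transform [GS91], and sparse-plus-low-rank attention to Scatterbrain [CDWSRR21]. The new part is constructing such a decomposition for every input. It uses two tools:

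1. A sketch whose errors can be listed efficiently (Section 3).
2. A geometric lemma which shows that, when many keys are nearly optimal, the effective value of $\rho$ can be halved with branching only $e^{cd}$, for any small constant $c$ (Sections 4 and 5).

The second tool is inspired by the rank-halving protocol of Nisan and Wigderson [NW95] and by Lovett's work [Lov16]. Its Gaussian tilts are those of stochastic localization [Eld13]. Theorem 4 combines a squaring trick of Williams [Wil18] with number fields, following [SXY26]. The embeddings of the field play the role of the code in [Rub18].

### Conventions

We use a real RAM with arithmetic, comparisons, square roots, exponentials and Gaussian samples. Values have polylogarithmic dimension; costs are linear in that dimension. We assume $n$ is large in terms of the fixed constants. The notation $\tilde O$ hides polylogarithmic factors, and "with high probability" means with probability $1-n^{-\omega(1)}$. Note that (1) implies $d\le C\ln n$.

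An *$r$-net partition* of a finite set greedily chooses centers at pairwise distance greater than $r$, and assigns each point to a center within distance $r$. A ball of radius $R$ in $\mathbb R^m$ contains at most $(1+2R/r)^m$ such centers.

## 2. The window theorem and its consequences

**Theorem 5.** Fix $C,b\ge1$, $\gamma\in(0,1]$ and $\eta\in(0,\frac12]$, and assume (1). In time $O(n^{1+\eta})$ one can build a data structure that stores $O(n^\eta)$ *canonical* subsets of $[n]$.

For any fixed query, it returns in expected time $O(n^{1-\delta})$:

- disjoint canonical sets $S_1,S_2,\dots$ and numbers $z_1,z_2,\dots$;
- an explicit set $E\subseteq[n]$, each member labeled by the $S_j$ containing it, if there is one.

With high probability, every $i\notin E$ satisfies:

- if $i\in S_j$, then $|s_i-z_j|\le\gamma\ln n$;
- if $i$ lies in no $S_j$, then $s_i<M-b\ln n$.

One can take $\delta=\Omega\big((\gamma/b)^2(\eta/C)^{21}\big)$, with an absolute implied constant.

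We prove this in Sections 3–5. First we derive the upper bounds from it.

**Summing polynomials.** Apply Theorem 5 with $\eta/3$ in place of $\eta$. Choose $\kappa=\Theta(\eta/\ln(C/\eta))$ in $(0,1)$ such that $\kappa\ln(e(1+C/\kappa))\le\eta/3$. Put $r=\lceil\kappa\ln n\rceil$. The number of monomials of degree at most $r$ in $d$ variables is

$$\binom{d+r}{r}\le \big(e(1+d/r)\big)^r=O(n^{\eta/3}).$$

For each canonical set $S$ and each such monomial $p$, store $\sum_{i\in S}p(k_i)(v_i,1)$. This takes time $\tilde O(n^{1+2\eta/3})$.

Let $P_j$ be any univariate polynomials of degree at most $r$. Expand $P_j(\langle q,k\rangle)$ in $k$, use the stored sums, and subtract the terms belonging to $E$. This computes all the sums

$$\sum_{i\in S_j\setminus E}P_j(s_i)\,(v_i,1) \tag{2}$$

in time $\tilde O(n^{2\eta/3}+|E|)$.

To turn the expected query time into a high-probability bound, interleave $\lceil\ln^2n\rceil$ independent copies and use the first to finish. We absorb polylogarithmic factors by halving $\delta$.

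**Proof of Theorem 1.** Take $b=a+2$ and $\gamma=(\kappa/e)e^{-(a+3)/\kappa}$. For fixed $a$ and $\eta$, this gives $\gamma\ge1/\mathrm{poly}(C)$.

Let $T$ be the Taylor polynomial of $\exp$ of degree $r-1$. For $|u|\le\gamma\ln n$,

$$\frac{|T(u)-e^u|}{e^u}\le n^{2\gamma}\Big(\frac{e\gamma\ln n}{r}\Big)^r\le n^{2\gamma-a-3}\le n^{-a-1}.$$

Define approximate weights by

$$\hat w_i=\begin{cases}e^{s_i}& i\in E,\\ e^{z_j}T(s_i-z_j)& i\in S_j\setminus E,\\ 0&\text{otherwise.}\end{cases}$$

By (2) we can compute $\sum_i\hat w_i(v_i,1)$. The omitted keys have total weight at most $n^{1-b}e^M$. Hence

$$\sum_i|\hat w_i-e^{s_i}|\le2n^{-a-1}\sum_ie^{s_i}. \tag{3}$$

It follows that $\sum_i\hat w_iv_i/\sum_i\hat w_i$ is within $O(n^{-a-1})$ of $\operatorname{Attn}(q)$. ∎

**Proof of Corollary 2.** Split the stream into blocks of $m=\lceil\sqrt n\rceil$ keys. Condition (1) holds for a block with $4C$ in place of $C$. Build the structure for each completed block, and scan the incomplete block directly. Guarantee (3) adds over blocks. The total time is $\tilde O(n^{2-\delta/2})$.

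To handle adaptivity, we use random rounding as in [SZ99]. Compute each answer to error $n^{-2a-4}$. Then round each coordinate to a grid of spacing $n^{-a-1}$ with a fresh uniform shift.

Consider the ideal execution that rounds the exact answers using the same shifts. Its inputs are independent of the coins of the data structures. So, with high probability, the structures answer all of those inputs accurately and on time.

Each exact coordinate lies within $n^{-2a-4}$ of a rounding boundary with probability at most $2n^{-a-3}$. Take a union bound over all steps and coordinates. Outside an event of probability $n^{-a}$, induction on the steps shows that the real and ideal executions coincide. ∎

**Proof of Theorem 3.** Map a point $x$ to $(x,x_1^2,\dots,x_d^2)$. Map a query $u$ to $(u,0)$ or to $\pm(2u,-1,\dots,-1)$, according to the problem. Each problem then asks for the largest of $n$ integer scores in dimension $2d$, with $\rho\le4dU^3$ after normalization. Condition (1) holds with constant $O(C\log 2C)$.

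Take $b=1$ and $\gamma=\kappa/2$. Each window contains at most $r+1$ integers. For each of them, interpolation gives a polynomial of degree at most $r$ that equals $1$ there and $0$ at the other integers of the window.

By (2), we obtain the exact number of keys in $S_j\setminus E$ with each score. Scanning $E$ then determines $M$.

To find a point attaining $M$, apply this construction separately to blocks of $\lceil\sqrt n\rceil$ points, and scan a block with the largest maximum. ∎

## 3. A sketch that lists its own errors

**Lemma 6 (sketch table).** Fix $\beta,\sigma\in(0,1)$. Given $m\le n$ points $x_i$ in the unit ball of $\mathbb R^d$, one can in time $\tilde O(m)$ partition them into at most $n^\beta$ cells and build a table with the following property.

For any fixed $y$ with $\|y\|\le2$, the table returns a number $z_S$ for each cell $S$ and an exception set $E_0$. It does so in expected time

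$$\tilde O\big(n^{2\beta}+m\,n^{-\beta\sigma^2/100}\big).$$

With high probability, $|\langle y,x_i\rangle-z_S|\le\sigma$ for all cells $S$ and all $i\in S\setminus E_0$.

*Proof.* Append a coordinate to make each $x_i$ a unit vector, and append $0$ to $y$. Let $N=\lfloor\beta\log_2n\rfloor$ and draw standard Gaussian vectors $g_1,\dots,g_N$. We use the sign sketch [Cha02] with its asymmetric estimator (see [ZDH25]):

$$h(x)=(\operatorname{sign}\langle g_j,x\rangle)_{j\le N},\qquad z(h)=\frac{\sqrt{\pi/2}}{N}\sum_jh_j\langle g_j,y\rangle.$$

Put $u=\langle x,y\rangle$. Each summand of $z(h(x))$ is distributed as $u|Z|+u'Z'$, where $Z,Z'$ are independent standard normals and $u^2+u'^2\le4$. So $z(h(x))$ has mean $u$, and it is distributed as a $\sqrt{2\pi/N}$-Lipschitz function of a standard Gaussian vector. Gaussian concentration gives

$$\Pr\big[|z(h(x))-u|>\sigma/3\big]\le p:=2e^{-N\sigma^2/(36\pi)}=O(n^{-\beta\sigma^2/100}).$$

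Draw independent sketches $h^0,\dots,h^R$ with estimators $z^0,\dots,z^R$, where $R=\lceil\ln n\rceil$. The cells are the classes of $h^0$, and $z_S$ is given by $z^0$. For each $l\ge1$, also bucket the points by the pair $(h^0,h^l)$. There are at most $Rn^{2\beta}$ buckets in total.

Both $z^0$ and $z^l$ are constant on a bucket. Let $E_0$ be the union of the buckets on which $|z^0-z^l|>2\sigma/3$.

For a given $l$, a point is listed only if one of its two estimates errs by more than $\sigma/3$. The expected total size of the listed buckets is therefore at most $2Rmp$.

Conversely, suppose $z^0$ errs by more than $\sigma$ on some point. That point is missed only if all $R$ other estimates err by more than $\sigma/3$. This has probability at most $p^R=n^{-\omega(1)}$. A union bound over the points finishes the proof. ∎

When $\rho=O(\log n)$, this lemma already gives the window decomposition: take $y=q/\rho$ and a constant $\sigma\le\gamma\ln n/\rho$. The next two sections reduce larger $\rho$ to this case.

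## 4. The cap lemma

Let $c_0$ be a sufficiently small absolute constant, and set

$$\alpha=c_0(\eta/C)^2,\qquad \xi=\alpha^5,\qquad t=\alpha d,\qquad\theta=2\alpha^2/d.$$

Until Section 5.5 we assume $d\ge\alpha^{-7}$. Then $t\ge\xi t\ge1/\alpha\ge100$.

Let $(x_i)_{i\in Y}$ be points in the unit ball, and let $\mu$ be the uniform measure on $Y$. For $g\in\mathbb R^d$, define a probability measure on $Y$ by

$$\mu_g(i)\propto\exp\big(\langle g,x_i\rangle-t\|x_i\|^2/2\big).$$

Let $c_g$ and $\Sigma_g$ be the mean and covariance of $x_i$ under $\mu_g$. Define

$$\Pi_g=\Sigma_g(\Sigma_g+\theta I)^{-1},\qquad F_g=\{i\in Y:\|(I-\Pi_g)(x_i-c_g)\|\le\alpha\}.$$

The matrix $\Pi_g$ is symmetric and satisfies $0\preceq\Pi_g\preceq I$. It acts as a soft projection onto the directions of large variance. Call $g$ *spread* if $\mu(F_g)\ge e^{-27t}$.

The *cap* of a vector $y$ is

$$G(Y,y)=\Big\{i\in Y:\langle y,x_i\rangle\ge\max_{l\in Y}\langle y,x_l\rangle-\xi\Big\}.$$

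**Lemma 7.** Suppose $\|y\|\le\sqrt2$ and $\mu(G(Y,y))\ge e^{-\xi t}$. Then with probability at least $e^{-17t}$, a vector $g\sim N(0,tI)$ is spread and satisfies $\|\Pi_gy\|\le\alpha$.

*Proof.* Write $G=G(Y,y)$ and $\mathcal A=\{g:\|\Pi_gy\|\le\alpha\}$. Applying $(u+\theta)^2\ge4u\theta$ to the eigenvalues of $\Sigma_g$ gives

$$\|\Pi_gy\|^2\le\frac{y^\top\Sigma_gy}{4\theta},\qquad 
\mathbb E_{\mu_g}\|(I-\Pi_g)(x_i-c_g)\|^2\le\frac{d\theta}4=\frac{\alpha^2}2. \tag{4}$$

*Step 1: a planted tilt preserves the cap.* Draw $i_0\sim\mu$ and then $g_0\sim N(tx_{i_0},tI)$. By Bayes' rule, $\mu_{g_0}$ is the posterior law of $i_0$. Hence $\mathbb E\,\mu_{g_0}(G)=\mu(G)$. Since $\mu_{g_0}(G)\le1$, the event

$$\mu_{g_0}(G)\ge e^{-\xi t}/2 \tag{5}$$

has probability at least $e^{-\xi t}/2$.

*Step 2: tilting toward $y$ makes the variance small.* Fix $g_0$ satisfying (5). Put

$$f_i=\langle y,x_i\rangle-\max_l\langle y,x_l\rangle\le0,\qquad \psi(\lambda)=\ln\mathbb E_{\mu_{g_0}}e^{\lambda f_i}.$$

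The function $\psi$ is convex, with $\psi(0)=0$ and $\psi'\le0$. Its second derivative is $\psi''(\lambda)=y^\top\Sigma_{g_0+\lambda y}\,y$.

By (5), $\psi(t)\ge-2\xi t-\ln2\ge-3\xi t$. Convexity gives $\psi'(t)\ge-3\xi$, and so

$$\int_t^{2t}\psi''(\lambda)\,d\lambda\le3\xi.$$

For uniform $\lambda\in[t,2t]$, we therefore have $\psi''(\lambda)\le6\xi/t=6\alpha^4/d$ with probability at least $1/2$. By (4), this implies $g_0+\lambda y\in\mathcal A$. Combining with Step 1,

$$\Pr[g_0+\lambda y\in\mathcal A]\ge e^{-\xi t}/4.$$

*Step 3: removing the planting.* Given $i_0$ and $\lambda$, the vector $g_0+\lambda y$ has law $N(u,tI)$ with $\|u\|\le4t$. Its likelihood ratio with respect to $N(0,tI)$ has second moment $e^{\|u\|^2/t}\le e^{16t}$. By Cauchy–Schwarz,

$$\Pr_{g\sim N(0,tI)}[g\in\mathcal A]\ge e^{-16t-2\xi t}/16\ge2e^{-17t}.$$

*Step 4: almost every $g$ is spread.* Let $\bar x=\mathbb E_\mu x_i$. Jensen's inequality gives

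$$\mu_g(i)/\mu(i)\le e^{t/2+\langle g,x_i-\bar x\rangle}.$$

Since $\|x_i-\bar x\|\le2$, the quantity $\chi(g)=\mathbb E_\mu(\mu_g(i)/\mu(i))^2$ has expectation at most $e^{9t}$. So $\chi(g)\le e^{26t}$ except with probability $e^{-17t}$.

By (4) and Markov's inequality, $\mu_g(F_g)\ge1/2$. By Cauchy–Schwarz, $\mu(F_g)\ge1/(4\chi(g))$. Thus $g$ is spread whenever $\chi(g)\le e^{26t}$. Subtracting the exceptional probability from the bound of Step 3 proves the lemma. ∎

## 5. Proof of the window theorem

We build a tree. Set

$$J=\lceil2\ln(1/\alpha)\rceil,\qquad H=\lfloor\alpha\ln n/d\rfloor,\qquad\tau=b\ln n.$$

All sketch tables use $\beta=\eta/4$. Every node and every table uses fresh randomness.

### 5.1 Invariants and two moves

A node stores:

- a set $X\subseteq[n]$ and vectors $(x_i)_{i\in X}$ in the unit ball;
- a scale $\Lambda$ and a positive definite matrix $Q$;
- a move counter $j\le J$ and a cut counter $h\le H$.

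A query visiting the node carries an offset $o$ and a vector $y$. We maintain

$$s_i=o+\Lambda\langle y,x_i\rangle\quad(i\in X),\qquad yy^\top\preceq Q, \tag{6}$$

$$Q\preceq(1+\alpha)^{2j}I\preceq2I,\qquad\operatorname{tr}Q\le\min\{1,\ 0.55^j+3\alpha\}\,d. \tag{7}$$

In particular, $\|y\|\le\sqrt2$. The root has $X=[n]$, $x_i=k_i$, $\Lambda=\rho$, $Q=I$ and $j=h=0$. The query starts there with $o=0$ and $y=q/\rho$.

We will use the following inequality, valid whenever $\|u'\|\le\alpha$:

$$(u+u')(u+u')^\top\preceq(1+\alpha)uu^\top+(1+1/\alpha)u'u'^\top\preceq(1+\alpha)(uu^\top+\alpha I). \tag{8}$$

Let $Y\subseteq X$, and let $\Pi=\Pi_g$, $c=c_g$ and $F_g$ be computed from $Y$. Each of the next two moves creates a child and increases $j$ by one. Anything not mentioned is unchanged.

**Key move**, allowed when $\operatorname{tr}(Q\Pi^2)\le\frac12\operatorname{tr}Q$. The child has key set $F_g$. Factor $(1+\alpha)(\Pi^2+\alpha I)=LL^\top$, and put

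$$x_i'=L^{-1}\big(x_i-(I-\Pi)c\big),\quad Q'=L^\top QL,\quad y'=L^\top y,\quad o'=o+\Lambda\langle y,(I-\Pi)c\rangle.$$

Apply (8) with $u=\Pi x_i$ and $u'=(I-\Pi)(x_i-c)$. Since $uu^\top\preceq\Pi^2$, this shows $\|x_i'\|\le1$. Invariant (6) is preserved for every query.

**Query move**, allowed when $\operatorname{tr}(Q\Pi^2)>\frac12\operatorname{tr}Q$. The child has key set $Y$ and

$$Q'=(1+\alpha)\big((I-\Pi)Q(I-\Pi)+\alpha I\big).$$

A query may enter this child only if $\|\Pi y\|\le\alpha$. In that case (8), with $u=(I-\Pi)y$ and $u'=\Pi y$, gives $yy^\top\preceq Q'$. Moreover, $\Pi^2+(I-\Pi)^2\preceq I$ implies $\operatorname{tr}(Q(I-\Pi)^2)\le\frac12\operatorname{tr}Q$.

After either move, $Q'\preceq(1+\alpha)^{2j+2}I$ and

$$\operatorname{tr}Q'\le(1+\alpha)\big(\tfrac12\operatorname{tr}Q+\alpha d\big)\le0.55\operatorname{tr}Q+1.1\alpha d.$$

So (7) is preserved as well.

### 5.2 The three kinds of node

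**Leaves** ($\Lambda\le2\tau/\xi$). Build a sketch table with $\sigma=\gamma\xi/(2b)$. Its cells are canonical sets. A visiting query outputs all the cells, with centers $o+\Lambda z_S$, and adds the table's exceptions to $E$. The error on every other key is at most $\Lambda\sigma\le\gamma\ln n$.

**Rescaling nodes** (not a leaf, and $j=J$). Here (7) gives $\operatorname{tr}Q\le4\alpha d=4t$. Factor $Q=LL^\top$ and take a $\frac12$-net partition of the points $L^\top x_i$. The cell with center $c$ becomes a child with

$$x_i'=2(L^\top x_i-c),\qquad\Lambda'=\Lambda/2,\qquad Q'=I,\qquad j'=0.$$

The query visits every child, with $y'=L^{-1}y$ and $o'=o+\Lambda\langle y',c\rangle$. The invariants are preserved.

The points $L^\top x_i$ lie in an ellipsoid whose semi-axes are at most $\sqrt2$ and have squares summing to at most $4t$. So at most $256t$ semi-axes exceed $1/8$. The projections of the centers onto those axes are more than $1/4$ apart. The number of children is therefore at most

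$$(1+8\sqrt2)^{256t}\le e^{660t}.$$

**Working nodes** (all others). Start with $Y=X$, and repeat the following round.

1. If $|Y|\le e^{-\xi t}|X|$, stop.
2. Draw $\lceil e^{18t}\rceil$ independent vectors $g\sim N(0,tI)$. Retain those that are spread for the current $Y$.
3. If some retained $g$ allows a key move, create that child, remove $F_g$ from $Y$, and begin a new round.
4. Otherwise, create a query-move child for every retained $g$, and stop.

Each removal takes at least an $e^{-27t}$ fraction of $Y$, so there are at most $e^{28t}$ rounds.

Call the final $Y$ the *core*. If it is nonempty, we also partition it into cells:

- If $h<H$, use a $\xi/16$-net partition. It has at most $(1+32/\xi)^d\le\alpha^{-6d}$ cells. Each cell becomes a *cut child*, with $h$ increased by one.
- If $h=H$, build a sketch table with $\sigma=\xi/8$.

A visiting query enters all key-move children. If it may enter some query-move child, it enters one of them. Otherwise it **cuts** the core, as follows.

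The net centers or the sketch table supply numbers $z_S$ and a set $E_0$ such that $|\langle y,x_i\rangle-z_S|\le\xi/8$ for $i\in S\setminus E_0$. For a net, $E_0$ is empty. Let $z^*$ be the largest of the exact values $\langle y,x_i\rangle$ with $i\in E_0$ and the numbers $z_S$ with $S\not\subseteq E_0$. Then

$$\Big|z^*-\max_{i\in Y}\langle y,x_i\rangle\Big|\le\xi/8.$$

*Keep* the cells with $z_S\ge z^*-3\xi/4$. If $h<H$, the query visits the kept cut children. If $h=H$, it adds $E_0$ and all keys of kept cells to $E$. The rest of the core is discarded.

### 5.3 Correctness and size

In a cut, the inequalities above give two facts about keys outside $E_0$.

- Every kept key lies in the cap $G(Y,y)$.
- Every discarded key has $\langle y,x_i\rangle<\max_{l\in Y}\langle y,x_l\rangle-\xi/2$. Since $\Lambda>2\tau/\xi$, its score is below $M-\tau$.

The visited children of any node have disjoint key sets. Thus every key reaches exactly one visited leaf, is added to $E$ by a cut, or is correctly discarded. This proves the output guarantee whenever all queried sketch tables succeed.

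By (1), a path contains at most $\log_2(2+\rho/\ln n)\le C\ln n/d$ rescalings. It therefore contains at most

$$D=\lfloor(J+1)C\ln n/d\rfloor$$

non-cut edges, and at most $H$ cut edges. Each node has at most $e^{660t}$ non-cut children and $\alpha^{-6d}$ cut children. Summing over the patterns of edge types, the number of nodes is at most

$$2^{D+H+1}e^{660tD}\alpha^{-6dH}\le 2n^{O(C\alpha\ln(1/\alpha))}\le2n^{\eta/4}.$$

The last step holds for small $c_0$, because $C\alpha\ln(1/\alpha)\le C\sqrt\alpha=\sqrt{c_0}\,\eta$.

The rounds at one node cost $\tilde O(ne^{46t})\le\tilde O(n^{1+\eta/4})$. Net partitions cost $\tilde O(n)$ per child. So preprocessing takes time $\tilde O(n^{1+\eta/2})$, and there are at most $2n^{\eta/2}$ canonical sets. By a union bound, all queried tables succeed with high probability.

### 5.4 Query time

Apart from listing keys, a query costs $\tilde O(n^{\eta/4+2\beta})=O(\sqrt n)$.

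The queried tables hold disjoint sets of keys. Each table is independent of the vector $y$ presented to it, and has $\sigma\ge\gamma\xi/(8b)$. By Lemma 6, listing all their exceptions has expected cost

$$n^{1-\Omega(\eta\,\xi^2\gamma^2/b^2)}. \tag{9}$$

It remains to count the keys kept by cuts with $h=H$. Say that a key *survives* at a working node if the query cuts its core $Y$ and the key lies in $G(Y,y)$.

**Claim.** Condition on the randomness at the ancestors of a visited working node. Then the expected number of survivors at that node is at most $2e^{-\xi t}|X|$.

*Proof.* The conditioning fixes $y$. Call a round *bad* if it draws samples, the current cap has relative size at least $e^{-\xi t}$, and no retained $g$ satisfies $\|\Pi_gy\|\le\alpha$.

By Lemma 7, each round is bad with conditional probability at most $\exp(-e^t)$. So some round is bad with probability at most $e^{28t}\exp(-e^t)\le e^{-\xi t}$.

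Suppose no round is bad and the query cuts. If the construction stopped in step 1, the whole core has at most $e^{-\xi t}|X|$ keys. If it stopped in step 4, the query could enter no query-move child, so the cap has at most $e^{-\xi t}|X|$ keys. ∎

Choose a uniformly random key. The visited nodes containing it form a path with at most $D+H+1$ nodes. Given the path so far and the randomness above its current node, the key is uniform in that node's set. By the Claim, it survives there with conditional probability at most $2e^{-\xi t}$.

When the tables succeed, a non-exceptional key kept at $h=H$ has survived $H+1$ times. Since $H+1\ge\alpha\ln n/d$, we have $D/(H+1)\le(J+1)C/\alpha\le\alpha^{-2}$. Using also $\xi t\ge1/\alpha$, the probability of $H+1$ survivals is at most

$$\binom{D+H+1}{H+1}(2e^{-\xi t})^{H+1}\le\big(2e(1+\alpha^{-2})e^{-\xi t}\big)^{H+1}\le e^{-\xi t(H+1)/2}\le n^{-\alpha^7/2}.$$

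Table failures contribute negligibly to the expected time. Together with (9), this gives

$$\delta=\Omega(\eta\,\alpha^{10}\gamma^2/b^2)=\Omega\big((\gamma/b)^2(\eta/C)^{21}\big).$$

### 5.5 Bounded dimension

Suppose now that $d<\alpha^{-7}$, a constant. We may assume $d\ge2$ and $q\ne0$. We may also assume that the keys are distinct, after a perturbation that changes each score by at most $1$.

Apply Matoušek's partition theorem [Mat92]. In time $O(n\log n)$, it partitions the keys into $O(n^\eta)$ classes of size $O(n^{1-\eta})$. Each class lies in a relatively open simplex. Every hyperplane crosses, that is, meets without containing, only $O(n^{\eta(1-1/d)})$ of these simplices. The classes are our canonical sets.

Given $q$, let $M'\le M$ be the largest score among one representative from each class. Consider the $O(1)$ hyperplanes

$$\langle q,k\rangle=M'-l\gamma\ln n,\qquad 0\le l\le\lceil b/\gamma\rceil+1.$$

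Put every class crossed by one of them into $E$, so that $|E|=O(n^{1-\eta/d})$. Every other class lies in a closed slab between consecutive hyperplanes, or below the last one. Output the former with the midpoints of their slabs, and discard the latter. Both guarantees hold with enough slack to absorb the perturbation.

This completes the proof of Theorem 5. ∎

## 6. The matching lower bound

We use two published facts.

**Fact A (Golod–Shafarevich with split primes; see [TV02]).** There are a constant $A$ and infinitely many primes $p$ with the following property. For every power of two $D\ge2$, some number field of degree $D$ has $|\mathrm{disc}|\le A^D$, and $p$ splits completely in it.

To obtain this form, fix an imaginary quadratic field with at least 20 ramified primes, and let $p$ split in it. By genus theory, its class group modulo the two primes above $p$ has 2-rank at least 17. By the Golod–Shafarevich criterion, the maximal unramified 2-extension in which both primes split completely is infinite. This extension has layers of every 2-power degree, all with the same root discriminant.

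**Fact B [Ban93].** For a lattice of rank $D$, the covering radius times the length of a shortest nonzero dual vector is at most $D$.

Let $\mathcal O$ be the ring of integers of a field from Fact A. Write $\|u\|_1=\sum_\sigma|\sigma u|$ and $\|u\|_2^2=\sum_\sigma|\sigma u|^2$, with sums over all $D$ complex embeddings.

A nonzero $u\in\mathcal O$ satisfies $\prod_\sigma|\sigma u|\ge1$. By the AM–GM inequality, $\|u\|_1\ge D$.

The dual lattice of $\mathcal O$ is the complex conjugate of the inverse different. Its nonzero elements have $\prod_\sigma|\sigma u|\ge A^{-D}$, and hence length at least $\sqrt D/A$. By Fact B, every class of $\mathcal O/p\mathcal O\cong\mathbb F_p^D$ has a representative of length at most $pA\sqrt D$.

**Proof of Theorem 4.** Suppose an $O(n^{2-\delta})$-time attention algorithm exists, with $\delta<1$. We solve OV in dimension $c\ln n$ for an arbitrary constant $c$.

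*Encoding.* Take a large constant prime $p$ from Fact A, and put $R=p^3A^2$. Let $D$ be the least power of two with $(p-1)D\ge c\ln n$.

Pad each Boolean vector $x$ with zeros and split it into $p-1$ pieces of length $D$. Lift the pieces to elements $\tilde x_l\in\mathcal O$ of length at most $pA\sqrt D$. Define

$$z(x,y)=\sum_{l<p}\tilde x_l\tilde y_l.$$

Each coordinate of its image in $\mathbb F_p^D$ is a sum of at most $p-1$ bits. So $x\perp y$ if and only if $z(x,y)\in p\mathcal O$. Also $\|z(x,y)\|_1\le RD$, by Cauchy–Schwarz.

Let $Z=\{z\in p\mathcal O:\|z\|_1\le RD\}$. Distinct elements are at $\ell_1$-distance at least $D$, so a volume argument gives

$$|Z|\le(2R+1)^D=n^{O(c\ln p/p)}\le n^{\delta/2}$$

for large $p$. It suffices to test, for each $z\in Z$, whether some pair has $z(x,y)=z$.

*A gap from few embeddings.* Let $m=\min\{D/2,\lfloor(d-1)/p^2\rfloor\}$. Since $\omega(1)\le d\le O(\log n)$, we have $m\ge1$ and $D/m=O(\ln n/d)$. Fix distinct embeddings $\sigma_1,\dots,\sigma_m$.

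Let $u\in\mathcal O$ be nonzero with $\|u\|_1\le2RD$, and let $T\subseteq[m]$ have size at least $m/2$. At least $D/2$ embeddings lie outside $T$. By AM–GM, the product of $|\sigma u|$ over those embeddings is at most $(4R)^D$. The product over $T$ is therefore at least $(4R)^{-D}$. A second use of AM–GM gives

$$\sum_{j\in T}|\sigma_ju|^2\ge \Gamma:=\frac m2(4R)^{-4D/m}. \tag{10}$$

*Inner products.* Choose $\zeta_j$ with $\zeta_j^2=\sigma_jz$. Define vectors in $\mathbb C^p$ by

$$a_j(x)=(\sigma_j\tilde x_1,\dots,\sigma_j\tilde x_{p-1},-\zeta_j),\qquad b_j(y)=(\sigma_j\tilde y_1,\dots,\sigma_j\tilde y_{p-1},\zeta_j).$$

Then $a_j^\top b_j=\sigma_j(z(x,y)-z)$. Both $\sum_j\|a_j\|^2$ and $\sum_j\|b_j\|^2$ are at most $2RD$.

Replace by zero every $a_j$ or $b_j$ whose squared norm exceeds $8RD/m$. For any pair $x,y$, at least $m/2$ indices are untouched on both sides.

Put $\phi(x)=(a_ja_j^*)_{j\le m}$ and $\phi'(y)=(\bar b_j\bar b_j^*)_{j\le m}$. These tuples of Hermitian matrices lie in a real Euclidean space of dimension $mp^2$. Each has squared norm at most $m(8RD/m)^2$, and

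$$\langle\phi(x),\phi'(y)\rangle=\sum_j|a_j^\top b_j|^2.$$

This inner product is $0$ if $z(x,y)=z$. Otherwise it is at least $\Gamma$, by (10).

*The attention instance.* Use the queries and keys

$$q_x=\sqrt{\ln n}\,\big(1,-\sqrt{3/\Gamma}\,\phi(x)\big),\qquad k_y=\sqrt{\ln n}\,\big(1,\sqrt{3/\Gamma}\,\phi'(y)\big),$$

padded with zeros to dimension $d$. Give these keys value $1$. Add one zero key with value $0$. To keep exactly $n$ keys, handle one input vector $y$ directly.

A matching pair has score $\ln n$, and every other pair $x,y$ has score at most $-2\ln n$. So $\operatorname{Attn}(q_x)\ge n/(n+1)$ if $x$ has a match, and $\operatorname{Attn}(q_x)\le1/n$ otherwise. Error $1/4$ distinguishes the two cases.

The norms satisfy

$$\|q_x\|^2,\ \|k_y\|^2\le\ln n\cdot\big(1+6(8RD/m)^2(4R)^{4D/m}\big)=\ln n\cdot2^{O(\ln n/d)}.$$

By hypothesis this is at most $\rho$ for large $n$, so the instance is admissible after rescaling.

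The advice consists of $d$ and the embeddings of the $2^D$ lifts and of $Z$. All magnitudes and inverse gaps are polynomial in $n$, so $O(\log n)$ bits per number suffice. Repeat each test $O(\log n)$ times to reduce the failure probability. We have then solved OV in time $\tilde O(n^{2-\delta/2})$ for every $c$, contradicting the conjecture. ∎

## 7. Limitations

The exponents $\delta$ are very small, and the algorithms are not proposed for practical use. They are analyzed on a real RAM, without a treatment of floating-point error.

Theorem 4 is conditional, and it uses advice to supply the number field. Two questions remain open: the best dependence of $\delta$ on $C$, and high-precision attention when $d=\omega(\log n)$ but $\rho=O(\log n)$.
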